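\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Alph{thmI}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Mon}{\operatorname{Mon}^2}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\SOt}{\widetilde{\operatorname{SO}}{}^+}
\newcommand{\W}{\mathsf W}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pr}{\operatorname{pr}}

\title[Monodromy beyond the known deformation types]{Monodromy of irreducible holomorphic symplectic manifolds beyond the known deformation types}
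\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the monodromy group of an irreducible holomorphic symplectic manifold without knowing its deformation type. Suppose that $b_2\geq7$ and that the Beauville--Bogomolov--Fujiki lattice is even and contains a hyperbolic plane. Under a condition on singular fibers, automatic when the Fujiki constant is prime to $6$, we prove that the discriminant group has at most two generators and that the monodromy group contains the stable special orthogonal group. Unless the discriminant group is $(\Z/2)^2$, the monodromy group is a subgroup of index at most four of Markman's group $\W$. In particular it is normal in the orthogonal group, which answers a question of Markman in this setting.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The Global Torelli Theorem \cite{Ver13,Mar11,BL22} reduces the bimeromorphic classification of symplectic varieties in a fixed deformation class to the knowledge of one group. For an irreducible holomorphic symplectic (IHS) manifold $X$ with Beauville--Bogomolov--Fujiki lattice $\Lambda=H^2(X,\Z)$, this is the monodromy group $\Mon(X)$. It has finite index in the group $\Or^+(\Lambda)$ of orientation preserving isometries.

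Wherever this group has been computed for a manifold, the answer has had the same shape. Let $A_\Lambda=\Lambda^\vee/\Lambda$ be the discriminant group, and set
\begin{align*}
\W(\Lambda)&=\{g\in\Or^+(\Lambda): g \text{ acts as }\pm1\text{ on }A_\Lambda\},\\
\SOt(\Lambda)&=\{g\in\Or^+(\Lambda): \det g=1 \text{ and } g\text{ acts trivially on }A_\Lambda\}.
\end{align*}
The second group has index at most four in the first. The monodromy group is $\W(\Lambda)$ for $K3^{[n]}$ type \cite{Mar08,Mar10}, its index two subgroup $\ker(\det\cdot\operatorname{disc})$ for Kummer type \cite{Mar23,Mon16}, and $\Or^+(\Lambda)$ for the two O'Grady types \cite{MR21,Ono22}. Onorati, Perego and Rapagnetta \cite{OPR} and Buelli \cite{Bue25} found the first two groups again for singular moduli spaces of sheaves on K3 and Abelian surfaces.

All these computations use explicit models, so they say nothing about other deformation types. Markman asked whether $\Mon(X)$ must at least be normal in $\Or(\Lambda)$ \cite[Question 10.5]{Mar11}. The purpose of this paper is to derive the common shape of the answer by an argument that uses no model.

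By the recent proofs of the SYZ conjecture \cite{EM26,OA26a} and of the conjecture on the base \cite{OA26b,Liu26}, every primitive isotropic $e\in\Lambda$ defines a Lagrangian fibration over $\PP^n$ on some deformations of $X$. We say that $e$ \emph{satisfies $(\ast)$} if, for a general such fibration, there is no \emph{hyperplane} of $\PP^n$ over which the general fiber has Kodaira type III or IV (Definition \ref{defstar}). Nothing is required of the other components of the discriminant. Sawon conjectures the much stronger statement that all general singular fibers are semistable \cite[Conjecture 1]{Saw22}. We normalize the Fujiki constant by $\int_Xa^{2n}=c_X(2n-1)!!\,(a,a)^n$.

\begin{thmI}[Theorem \ref{main}, Lemma \ref{six}]\label{thmA}
Let $X$ be an IHS manifold of dimension $2n\geq4$ with $b_2(X)\geq7$, whose lattice $\Lambda$ is even and contains a hyperbolic plane. Assume that the integer $c_X$ is prime to $6$ or, more generally, that the isotropic vectors of divisibility one satisfy $(\ast)$. Then $A_\Lambda$ is generated by two elements and
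\[\SOt(\Lambda)\subseteq\Mon(X).\]
If $A_\Lambda\not\simeq(\Z/2)^2$, then moreover $\Mon(X)\subseteq\W(\Lambda)$.
\end{thmI}

The assumptions on $\Lambda$ hold for all known deformation types. The exception is necessary: O'Grady's sixfolds have $A_\Lambda\simeq(\Z/2)^2$ and $\Mon(X)\neq\W(\Lambda)$. Under the hypotheses of Theorem \ref{thmA}, Markman's question has a positive answer, except possibly when $\Lambda$ has the discriminant form of $D_4$ (Corollary \ref{normal}).

A lower bound survives for arbitrary lattices.

\begin{thmI}[Corollary \ref{anylattice}]\label{thmB}
Let $X$ be an IHS manifold of dimension $2n\geq4$ with $b_2(X)\geq8$, all of whose primitive isotropic vectors satisfy $(\ast)$. For any two orthogonal isotropic vectors $e,e'\in\Lambda$, the isometry
\[x\longmapsto x+(e,x)e'-(e',x)e\]
is a monodromy operator. Hence $\Mon(X)$ contains a normal subgroup of finite index of $\Or(\Lambda)$ that depends only on $\Lambda$.
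\end{thmI}

We have not been able to remove the condition $(\ast)$; Remark \ref{obstacle} locates the difficulty. The method also does not decide which of the groups between $\SOt(\Lambda)$ and $\W(\Lambda)$ occurs.

\subsection*{Outline of the proof}
Let $\Lambda_e=e^\perp/\Z e$. The Eichler transvections along $e$ that are monodromy operators form a subgroup $T_e\subseteq\Lambda_e^\vee$. Both theorems follow from the fact that $D_e=\Lambda_e^\vee/T_e$ has two generators and carries an almost scalar action of the stabilizer of $e$ (Theorem \ref{defect}).

To see this, we restrict the fibration to a general line $\ell\subset\PP^n$. The parabolic cohomology of $\ell$ with coefficients in the first homology of the fibers splits as $(\Lambda_e\otimes\Q)\oplus R$. Here $R$ is definite, and moving $\ell$ makes it an irreducible representation of a finite group $G$. This decomposition, and the root system in $R$ coming from tangent lines to the discriminant, are due to Fu, Wang and Zheng \cite{FWZa,FWZb}, who use them to bound $b_2$.

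We add two ingredients. First, $D_e$ is a subquotient of the finite group that glues the two summands over $\Z$. This uses translations by sections, a classical source of transvections for elliptic K3 surfaces. Second, $G$ is Abelian modulo reflections. This is proved by a Zariski-type argument, and it spares us any study of the fibers in codimension two. It forces the root system to have very few components, so the glue group is controlled by the discriminant group of an irreducible root system. The sign $\pm1$ in the definition of $\W(\Lambda)$ then comes from the symmetries of a Dynkin diagram.

\subsection*{Plan of the paper}
Section \ref{s1} fixes the notation and lists what we use about Lagrangian fibrations. Section \ref{s2} compares $D_e$ with the glue group, and Section \ref{s3} studies $G$. The two theorems are proved in Section \ref{s4}, and Section \ref{s5} draws the consequences for normality and for the Torelli Theorem. The statements that involve only lattices are in Appendix \ref{app}.

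\section{Preliminaries}\label{s1}

In this Section we introduce the group $D_e$ and the family of fibrations used to study it. Throughout, $X$ is an IHS manifold of dimension $2n\geq4$ with $b=b_2(X)\geq7$, and $\Lambda=H^2(X,\Z)$.

\subsection{Transvections}
Let $e\in\Lambda$ be primitive and isotropic. Its \emph{divisibility} is the positive generator of $(e,\Lambda)$. The lattice $\Lambda_e=e^\perp/\Z e$ has signature $(2,b-4)$. For $a\in e^\perp\otimes\Q$ set
\[t(e,a)(x)=x-(a,x)e+(e,x)a-\tfrac12(a,a)(e,x)e.\]
This identifies $\Lambda_e\otimes\Q$ with the group of rational isometries that fix $e$ and act trivially on $\Lambda_e$. Let
\[T_e=\{a\in\Lambda_e\otimes\Q: t(e,a)\in\Mon(X)\}.\]
Evaluating on $e^\perp$ shows that $T_e\subseteq\Lambda_e^\vee$. If $e$ has divisibility one, evaluating on a vector $x$ with $(e,x)=1$ shows that $T_e\subseteq\Lambda_e$. We put
\[D_e=\Lambda_e^\vee/T_e.\]
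The stabilizer $\Mon(X)_e$ acts on $D_e$, because $g\,t(e,a)g^{-1}=t(e,ga)$.

\subsection{Lagrangian fibrations and their deformations}

\begin{thm}\label{syz}
Let $e$ be a primitive nef isotropic class on an IHS manifold $X'$ of dimension $2n$. There is a Lagrangian fibration $f\colon X'\to\PP^n$ with $c_1(f^*\cO(1))=e$. It extends to a family of Lagrangian fibrations over the germ of deformations of $X'$ on which $e$ stays of type $(1,1)$.
\end{thm}

The existence of $f$ is proved in \cite{EM26,OA26a}. For the base see \cite{OA26b,Liu26} and \cite[Section 2.1]{FWZb}. The primitivity of $f^*\cO(1)$ is in \cite{KOS26,KV26}, and the last assertion is in \cite{Mat16}.

\begin{thm}\label{facts}
Let $f\colon X'\to\PP^n$ be as above, with $X'$ projective.
\begin{enumerate}
\item The map $f$ is equidimensional and $R^if_*\cO_{X'}\simeq\Omega^i_{\PP^n}$. The kernel of the restriction of $H^2(X',\Z)$ to a smooth fiber is $e^\perp$ \cite{Mat00,Mat05,Mat16}.
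\item The set $\Delta$ of critical values is a hypersurface \cite{HO09}.
\item If $X'$ has Picard number two, the fiber over a general point of a component of $\Delta$ is reduced, of type {\rm I, II, III} or {\rm IV} \cite[Corollary 1.2]{KOS26}. In type {\rm I}, the local monodromy $\tau$ on the first homology is unipotent with $\rk(\tau-1)=1$. In the other types $\rk(\tau-1)=2$, and $\tau$ has order $6$, $4$, $3$ respectively (\cite{Kim26}; see \cite[Section 2.2]{FWZa}).
\end{enumerate}
\end{thm}

Let $\fM$ be the component of the moduli space of marked pairs that contains $(X,\mathrm{id})$. The periods orthogonal to $e$ form two connected components. On exactly one of them, $\Omega_e^+$, the class $e$ lies in the closure of the positive cone.

Consider the pairs in $\fM$ with period in $\Omega_e^+$ and Picard group $\Z e$. Their K\"ahler cone is the positive cone, so $e$ is nef and each pair is determined by its period \cite[Theorem 2.2]{Mar11}. Their periods fill the complement of countably many hypersurfaces in $\Omega_e^+$, so these pairs form a path connected set. By Theorem \ref{syz}, the pairs on which $e$ defines a fibration form an open subset of the preimage of $\Omega_e^+$. Let $\fM_e$ be its connected component containing the pairs just considered. It is stable under $\Mon(X)_e$, acting on markings.

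Locally on $\fM_e$, the critical values of the family of fibrations form an analytic subset of a $\PP^n$-bundle. We call a line in a fiber of this bundle \emph{transverse} if it meets that subset transversally, at smooth points of codimension one. The couples
\begin{equation}\label{couples}
(\text{point of }\fM_e,\ \text{transverse line})
\end{equation}
form the complement of a proper analytic subset in a Grassmann bundle over $\fM_e$. Hence they form a connected space.

\subsection{The condition $(\ast)$}

\begin{defn}\label{defstar}
A point of $\fM_e$ is \emph{general} if it is projective, has Picard number two and admits a transverse line. Such points are dense. The vector $e$ \emph{satisfies $(\ast)$} if, for some general point, no hyperplane contained in $\Delta$ has general fiber of type III or IV.
\end{defn}

\begin{lem}\label{six}
If $e$ has divisibility one, then $c_X$ is an integer. If this integer is prime to $6$, then $e$ satisfies $(\ast)$.
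\end{lem}

\begin{proof}
Choose $e^*$ with $(e,e^*)=1$ and identify $\Lambda_e$ with $\langle e,e^*\rangle^\perp$. Write a period as $\sigma_0+ze$ with $\sigma_0\in\Lambda_e\otimes\C$. For $a\in\Lambda_e$, the class $e^*+a$ has type $(1,1)$ when $z=-(a,\sigma_0)$. These values are dense in $\C$ for very general $\sigma_0$. So some general point of $\fM_e$ carries a line bundle $M$ with $(M,e)=1$. For a smooth fiber $F$, the Fujiki relation gives $\chi(F,M)=M^n\cdot F/n!=c_X$.

Suppose that a general singular fiber $F_0$ has type III or IV, and let $r=2$ or $3$ accordingly. By \cite{HO09,Kim26}, $F_0$ is a bundle of Kodaira curves over an Abelian variety $Z$ of dimension $n-1$. Its singular locus is a section, on which the Hamiltonian flows act transitively. The normalization of $F_0$ is a $\PP^1$-bundle over an \'etale cover $Z'\to Z$ of degree $r$, possibly disconnected. The section $Z'$ has homogeneous, hence numerically trivial, normal bundle.

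Every vertical divisor has class in $\Z e$, hence is a pullback. So the preimage of a component of $\Delta$ is irreducible, and all the rulings have the same $M$-degree $d$. Therefore
\[c_X=\frac{M^n\cdot F_0}{n!}=\frac{nd\,(M^{n-1}\cdot Z')}{n!}=r\,d\,\chi(Z,M),\]
which is divisible by $2$ or by $3$.
\end{proof}

\section{A comparison between $D_e$ and a glue group}\label{s2}

In this Section we relate $D_e$ to the cohomology of a line in the base. The condition $(\ast)$ plays no role here. We replace $X$ by a general point of $\fM_e$, with fibration $f$ and ample class $M$.

\subsection{The cohomology of a line}
Let $B^\circ=\PP^n\setminus\Delta$. Let $V$ be the local system on $B^\circ$ with fibers $H_1(F,\Z)$, so that $V^\vee=R^1f_*\Z$. The class $\theta=M|_F$ defines a map $V\to V^\vee$. We identify $V_\Q$ with $V_\Q^\vee$ by means of $\theta/(M,e)$. By Theorem \ref{facts}(1), the identification is the same for any class $M$ with $(M,e)\neq0$.

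Fix a general plane $P\subseteq\PP^n$ and a general line $\ell\subset P$. Write $j\colon C=\ell\cap B^\circ\to\ell$ and
\[H_\Q=H^1(\ell,j_*V_\Q)\subseteq H^1(C,V_\Q).\]
Cup product gives a nondegenerate symmetric form on $H_\Q$. Let $H$ be the lattice of classes of $H_\Q$ that come from $H^1(C,V)$. By Poincar\'e duality on $C$, the dual lattice $H^\vee$ is the image of $H^1_c(C,V^\vee)$.

A class in $e^\perp$ vanishes on the smooth fibers. So the Leray spectral sequence attaches to it a class in $H^1(B^\circ,V^\vee)$. Restricting to $C$ gives a map $\rho\colon\Lambda_e\otimes\Q\to H^1(C,V_\Q)$. Finally, let $G\subseteq\Or(H)$ be the monodromy group obtained by moving $\ell$ among the lines of $P$ that meet $\Delta\cap P$ transversally.

Apart from the normalization of the form, the next statement is contained in \cite[Section 2]{FWZb}, where $n\geq6$ is assumed. We include a proof for all $n\geq2$.

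\begin{prop}\label{line}
For a suitable sign of the form on $H_\Q$, the map $\rho$ is an isometry from $\Lambda_e\otimes\Q$ onto $H_\Q^G$. The orthogonal complement $R$ of its image is definite. It is either zero or an irreducible rational representation of $G$.
\end{prop}

\begin{proof}
By the decomposition theorem, $H^2(X,\Q)$ is made up of the classes of vertical divisors, of $IH^1(\PP^n,V_\Q)$, and of $H^0(B^\circ,R^2f_*\Q)=\Q\theta$. The vertical divisors span $\Q e$, so $\Lambda_e\otimes\Q\simeq IH^1(\PP^n,V_\Q)$. By weak Lefschetz this space equals $IH^1(P,V_\Q)$ and injects into $H_\Q$. The global invariant cycle theorem, applied to the incidence variety of $P$, shows that the image is $H_\Q^G$.

For $a,a'\in\langle e,M\rangle^\perp$, the Fujiki relation gives
\[\int_{f^{-1}(\ell)}aa'M^{n-1}=\frac{(a,a')}{n\,(M,e)}\int_F\theta^n.\]
For $\alpha,\alpha'\in H^1(F,\Q)$ we have $\int_F\alpha\alpha'\theta^{n-1}=\pm\frac1n\theta^{-1}(\alpha,\alpha')\int_F\theta^n$. Computing the first integral by the Leray spectral sequence, we find that $\rho$ is an isometry up to a universal sign.

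By \cite{Zuc79}, $H_\Q$ is a polarized Hodge structure of weight two, and it is a summand of $H^2(f^{-1}(\ell),\Q)$. Theorem \ref{facts}(1) gives
\[h^2(\cO_{f^{-1}(\ell)})=h^1(\Omega^1_{\PP^n}|_\ell)+h^0(\Omega^2_{\PP^n}|_\ell)=1.\]
Since $\Lambda_e$ already has $h^{0,2}=1$, the space $R$ has type $(1,1)$ and is definite.

We claim that $V_\Q$ is irreducible. It is semisimple, and $\mathcal B=\operatorname{End}(V_\Q)$ carries a Hodge structure of weight zero and the involution defined by $\theta$. The self-adjoint elements correspond to invariant alternating forms, so they are scalars. Hence $\mathcal B$ is $\Q$, a quadratic algebra or a quaternion algebra. If $\mathcal B$ has type $(0,0)$, the involution is positive, so $\mathcal B$ is a division algebra and the claim follows. Otherwise $\mathcal B_\C\simeq M_2(\C)$ contains an element of type $(1,-1)$. Then the $\mathcal B_\C$-module $\Lambda_e\otimes\C$ is a direct sum of planes, each containing a vector of type $(2,0)$ or $(0,2)$. This gives $b-2\leq4$, a contradiction.

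So the intersection complex of $V_\Q$ on $P$ is simple. Its Radon transform has at most one nonconstant simple constituent \cite[Theorems 5.3 and 5.5]{Bry86}, and the general stalk of this transform is $H_\Q$. As $R$ is semisimple and has no invariants, it is zero or irreducible.
\end{proof}

\subsection{The integral structure}
We now write $H_\Q=(\Lambda_e\otimes\Q)\oplus R$. Let $\pr$ be the first projection, and let $H_\Lambda$ and $H_R$ be the intersections of $H$ with the two summands. The \emph{glue group} is
\[\Gamma=H/(H_\Lambda\oplus H_R)\simeq\pr(H)/H_\Lambda.\]
The main result of the Section is the following.

\begin{thm}\label{glue}
We have $H_\Lambda\subseteq T_e\subseteq\Lambda_e^\vee\subseteq\pr(H)$, so $D_e$ is a subquotient of $\Gamma$. The action on $\Lambda_e\otimes\Q$ of any $g\in\Mon(X)_e$ extends to an isometry of $H$.
\end{thm}

We treat the two outer inclusions separately. Both proofs use Zariski's theorem that $\pi_1(C)\to\pi_1(B^\circ)$ is surjective.

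\begin{lem}\label{lower}
We have $H_\Lambda\subseteq T_e$.
\end{lem}

\begin{proof}
Deform $X$ slightly, keeping $e$ and $M$ of type $(1,1)$. The line stays transverse, so $H$ and $\rho$ are constant. The real vectors of $\Lambda_e\otimes\mathbb R$ that have type $(1,1)$ on some such deformation contain an open cone. The points of $H_\Lambda$ in an open cone generate $H_\Lambda$. It is thus enough to treat a class $s\in H_\Lambda$ that has type $(1,1)$ on a nearby fibration $X'$, and we work on $X'$.

Let $\mathcal A\to B^\circ$ be the Abelian scheme of translations of the fibers. The exponential sequence attaches to each section of $\mathcal A$ a class in $H^1(B^\circ,V)$. Lift $s$ to $\tilde s\in H^1(C,V)$. A multiple of $s$ is the image under $\rho$ of a line bundle, which defines an algebraic section of the dual Abelian scheme. Apply an isogeny to $\mathcal A$ that is a sufficiently divisible multiple of $\theta^{-1}$. We obtain an algebraic section $\nu$ of $\mathcal A$ whose class on $C$ is $N\tilde s$, for some $N>0$.

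The $N$-th roots of $\nu$ form a finite \'etale torsor under $V/NV$, whose class is that of $\nu$ modulo $N$. It is trivial on $C$, hence on $B^\circ$. So $\nu=N\nu'$, where $\nu'$ is an algebraic section with class $s$ in $H$.

Translation by $\nu'$ is a birational automorphism of $X'$, so it acts on $\Lambda$ by a monodromy operator $g$ \cite[Section 3.1]{Mar11}. This operator fixes $e$. It is trivial on $\Lambda_e$, since translations act trivially on $V$ and $\rho$ is injective. Hence $g=t(e,a)$ for some $a$, and $gM-M\equiv(M,e)a$ modulo $e$. On the other hand, the line bundle $gM-M$ defines the image of $\pm\nu'$ under the polarization $\theta$. Given our identification of $V_\Q$ with $V_\Q^\vee$, this says that $a=\pm s$.
\end{proof}

\begin{lem}\label{upper}
We have $H^\vee\cap(\Lambda_e\otimes\Q)\subseteq\Lambda_e$.
\end{lem}

\begin{proof}
Let $D$ be a small disc transverse to $\Delta$ at a general point, and let $X_D=f^{-1}(D)$. The Wang and Gysin sequences read
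\begin{gather*}
0\to\Z\to H^1(X_{D^*},\Z)\to H^1(F,\Z)^\tau\to0,\\
0\to H^1(X_D,\Z)\to H^1(X_{D^*},\Z)\to\Z^I\to H^2(X_D,\Z),
\end{gather*}
where $I$ is the set of components of the singular fiber. This fiber is reduced. By Zariski's lemma the kernel of the last map is generated by $(1,\dots,1)$, which is the image of $1\in\Z$. Thus $H^1(X_D,\Z)\simeq H^1(F,\Z)^\tau$. Consequently there is an open set $B^1\supseteq B^\circ$, with complement $\Sigma$ of codimension at least two, on which $\Delta$ is smooth and $R^1f_*\Z$ is the direct image of $V^\vee$.

An element of $H^\vee\cap(\Lambda_e\otimes\Q)$ is represented by a class $y\in H^1(C,V^\vee)$ that vanishes near the punctures and has a nonzero multiple coming from $B^\circ$. Let $K$ be the kernel of $\pi_1(C)\to\pi_1(B^\circ)$. The restriction of $y$ to $K$ is a torsion element of $\operatorname{Hom}(K,H^1(F,\Z))$, so it is zero. Hence $y$ comes from $B^\circ$. It vanishes on a meridian of every component of $\Delta$, so it extends to $H^1(B^1,R^1f_*\Z)$.

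The obstruction to lifting $y$ to $H^2(f^{-1}(B^1),\Z)$ is $d_2y\in H^3(B^1,\Z)$. This class is torsion, because $f^*$ is injective on rational cohomology. But $H^3(B^1,\Z)$ embeds in $H^4_\Sigma(\PP^n,\Z)$, which is free on the components of $\Sigma$ of codimension two. So $y$ lifts. Since $f$ is equidimensional, $H^2(f^{-1}(B^1),\Z)=\Lambda$. The lift vanishes on $F$, so it lies in $e^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
The dual of the lattice $H^\vee\cap(\Lambda_e\otimes\Q)$ is $\pr(H)$. So Lemmas \ref{lower} and \ref{upper} give the inclusions. For $g\in\Mon(X)_e$, join $((X,\mathrm{id}),\ell)$ to $((X,g),\ell)$ by a path in the connected space \eqref{couples}. Along it the punctured line, the local system $V$ and its identification with $V^\vee_\Q$ are topologically locally constant. Hence so are $H$, its form and $\rho$. Parallel transport, in the appropriate direction, is the required isometry.
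\end{proof}

\section{The monodromy of lines modulo reflections}\label{s3}

This Section contains the geometric input on the group $G$. We assume that $e$ satisfies $(\ast)$ and that $X$ is a general point as in Definition \ref{defstar}. From now on $\Delta$ denotes the plane curve $\Delta\cap P$.

Let $\widehat G$ be the group of isometries of $H$ that are the identity on $\Lambda_e\otimes\Q$. It is finite, since $R$ is definite, and it contains $G$. Let $G_0$ be the normal subgroup generated by all the reflections in $\widehat G$.

\begin{prop}\label{abelian}
The image of $G$ in $\widehat G/G_0$ is Abelian. It is generated by elements $c_x$, indexed by the singular points $x$ of $\Delta$, whose product is $1$. For $x\neq x'$, there are representatives $w,w'\in G$ of $c_x,c_{x'}$ with
\[\rk\big((w-1)(w'-1)\big)\leq2.\]
If $3$ does not divide $|G|$, this rank is at most $1$.
\end{prop}

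The lines that are not transverse to $\Delta$ form a curve in the dual plane $P^\vee$. Its components are the dual curves of the nonlinear components of $\Delta$, and the pencils $x^\vee$ of lines through the singular points $x$. We start with the dual curves (compare \cite[Section 4]{FWZb}).

\begin{lem}\label{tangent}
The monodromy $w$ around a dual curve lies in $G_0$.
\end{lem}

\begin{proof}
A general point of the dual curve is a line with one simple tangency, transverse elsewhere. The map $w-1$ factors equivariantly through the vanishing cycles at the point of tangency. By the Thom--Sebastiani formula these form the space $\im(\tau-1)$, with monodromy $-\tau$. By Theorem \ref{facts}(3), $w$ is the identity, a reflection, or a rotation of a plane of order $3$, $4$ or $6$. Lemma \ref{rotation} covers the last case.
\end{proof}

The monodromy therefore induces a homomorphism
\begin{equation}\label{arr}
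\pi_1\Big(P^\vee\setminus\bigcup_xx^\vee\Big)\longrightarrow\widehat G/G_0 .
\end{equation}
We study it near a point $\ell_0\in P^\vee$ where several pencils meet.

Let $x_1,\dots,x_s$ be the points where $\ell_0$ meets the closure of $\Delta\setminus\ell_0$. Choose affine coordinates with $\ell_0=\{u=0\}$ and all the $x_i$ at finite distance. The second coordinate $v$ identifies every nearby line with $\ell_0$. Fix small disjoint open discs $D_i\ni x_i$ and consider the lines
\[\ell_y=\{u=\varepsilon(v-y)\},\]
where $y$ varies in a large disc with neighborhoods of the $\overline{D_i}$ removed. A line close to $\ell_0$ that is tangent to $\Delta$ near $x_i$ meets $\ell_0$ near $x_i$. So all the $\ell_y$ are transverse to $\Delta$ when $\varepsilon\neq0$ is small.

Let $\gamma_1,\dots,\gamma_s$ be standard loops in which $y$ turns around $D_1,\dots,D_s$, and let $w_i\in G$ be their monodromies. In the complement of the pencils, $\gamma_i$ is a meridian of $x_i^\vee$ if $x_i$ is singular on $\Delta$, and is trivial otherwise. These loops generate the local fundamental group at $\ell_0$, and their product is central in it.

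\begin{lem}\label{local}
The $w_i$ commute modulo $G_0$. For $i\neq k$, the rank of $(w_i-1)(w_k-1)$ is at most $2$, and it is at most $1$ if $3$ does not divide $|G|$.
\end{lem}

\begin{proof}
Call a simple representation of the free group on the $\gamma_i$ \emph{separated} if at most one $\gamma_i$ acts nontrivially. The representation $H_\Q$ is semisimple. On a sum of separated representations $(w_i-1)(w_k-1)=0$ for $i\neq k$, and in particular the $w_i$ commute.

Put $Y=\ell_y\setminus\bigcup D_i$ and $\mathcal K=j_*V_\Q$. There is an exact sequence of representations
\[\bigoplus_iH^1_c(D_i,\mathcal K)\longrightarrow H_\Q\longrightarrow H^1(Y,\mathcal K).\]
For $k\neq i$, the pair $(D_i,\mathcal K)$ stays locally constant while $y$ crosses $D_k$. So $\gamma_k$ acts trivially on $H^1_c(D_i,\mathcal K)$, and the left term has only separated factors. We examine the right term in three cases, which are exhaustive by $(\ast)$.

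\emph{Case 1: $\ell_0\not\subset\Delta$.} Then $\mathcal K|_Y$ is a local system that does not depend on $y$. All factors of $H_\Q$ are separated.

\emph{Case 2: $\ell_0\subset\Delta$ has type {\rm I}.} The meridian of $\ell_0$ is central in the fundamental group of a punctured tubular neighborhood of $\ell_0\setminus\bigcup D_i$. So $V'=\ker(\tau-1)$ and $V''=V_\Q/V'$ are local systems there. They extend across $\ell_0$, hence their restrictions to $Y$ do not depend on $y$. The sheaf $\mathcal K|_Y$ is an extension of $\ker(V''\to V''_y)$ by $V'$. Thus all factors of $H^1(Y,\mathcal K)$ are trivial, except possibly the line $V''_y$. The $w_i$ commute, and the rank in question is at most $1$.

\emph{Case 3: $\ell_0\subset\Delta$ has type {\rm II}.} The polynomials $t-1$ and $t^2-t+1$ generate the unit ideal of $\Z[t]$. So on the same neighborhood there is an orthogonal splitting \emph{over $\Z$},
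\[V=E\oplus\ker(\tau-1),\qquad E=\im(\tau-1).\]
The second summand contributes only trivial factors. The first has rank one over $\Z[\tau]\simeq\Z[\zeta]$, where $\zeta=e^{2\pi\sqrt{-1}/6}$. On $Y\setminus\{y\}$ it has monodromy $\zeta$ around $y$ and $\zeta^{m_i}$ around $D_i$, with $0\leq m_i\leq5$.

Let $Y^\circ$ be the interior of $Y\setminus\{y\}$, and let $R_0$ be the image of $H^1_c(Y^\circ,E_\Q)$ in $H_\Q$. The cokernel of $H^1_c(Y^\circ,E_\Q)\to H^1(Y^\circ,E_\Q)$ embeds in $\bigoplus H^1(\partial D_i,E_\Q)$. Hence $H_\Q/R_0$ has only separated factors. If $R_0=0$ we are done, so assume $R_0\neq0$.

The loop $\gamma_1\cdots\gamma_s$ is freely homotopic to a loop of lines $u=\mathrm{const}$ turning once around $\ell_0$. It therefore acts on $R_0$ as $\tau^{\pm1}$. So $3$ divides $|G|$, and $R_0$ is orthogonal to the invariants. Thus $R_0\subseteq R$ is definite. It follows that $R_0$ is the quotient of $H^1_c(Y^\circ,E_\Q)$ by the radical of the cup product, that is, the parabolic cohomology of $E$.

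For a rank one local system on a punctured sphere with exponents $\mu_p\in(0,1)$, the Hermitian form on this cohomology has signature $\big(\sum\mu_p-1,\ \sum(1-\mu_p)-1\big)$ \cite[Corollary 2.21]{DM86}. Here the exponents are $1/6$ and the nonzero $m_i/6$. The equality $\sum(1-\mu_p)=1$ would leave only two punctures and give $R_0=0$. Definiteness therefore forces
\begin{equation}\label{five}
m_1+\dots+m_s=5.
\end{equation}
If $m_i=0$, then $w_i$ is trivial on $R_0$. Otherwise it acts on $R_0$ as a complex reflection over $\Q(\zeta)$ with eigenvalue $\zeta^{\pm(1+m_i)}$ \cite[Section 9]{DM86}. So $w_i-1$ has rational rank at most $2$ on $R_0$. This proves the bound on the rank.

Let $g_i$ be the isometry equal to $w_i$ on $R_0$ and to the identity on $R_0^\perp$. We claim that $g_i\in G_0$ when $m_i\leq1$. This is clear for $m_i=0$, so let $m_i=1$. Take a disc $D$ containing $\overline{D_i}$ and the path of $y$, and disjoint from the other discs. Put $\Omega=D\setminus(\overline{D_i}\cup\{y\})$. Since $\zeta-1$ is a unit of $\Z[\zeta]$, the system $E$ has no integral cohomology on $\partial D_i$ or on a circle around $y$. Outside $D$ it is constant along $\gamma_i$. Hence the variation of $\gamma_i$ is defined over $\Z$, as a map $H^1(\Omega,E)\to H^1_c(\Omega,E)$. Consider the composition
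\[H^1(C,V)\longrightarrow H^1(\Omega,E)\xrightarrow{\ \mathrm{var}\ }H^1_c(\Omega,E)\longrightarrow H,\]
whose first map uses the integral projection $V\to E$. Rationally, it equals $w_i-1$ on $R_0$, and it vanishes on $R_0^\perp$ by Poincar\'e duality on $\Omega$. So it induces $g_i-1$, and $g_i$ preserves $H$. As $g_i$ is a rotation of a plane of order $3$, Lemma \ref{rotation} proves the claim.

For $m_i\leq1$, the element $w_ig_i^{-1}$ is trivial on $R_0$ and equals $w_i$ on $R_0^\perp$. It commutes with every $w_k$, so $w_i$ commutes with every $w_k$ modulo $G_0$. By \eqref{five}, at most two indices have $m_i\geq2$. The corresponding elements also commute modulo $G_0$, because $w_1\cdots w_s$ is central in the local image of \eqref{arr}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{abelian}]
Choose small balls around the intersection points of the pencils. Removing them does not change the fundamental group in \eqref{arr}. Now perturb the pencils to lines in general position. The complement outside the balls is unchanged. Inside each ball we get the complement of a generic affine arrangement, whose fundamental group is the Abelianization of the former local group. By van Kampen's theorem and Lemma \ref{local}, the map \eqref{arr} factors through the fundamental group of the complement of lines in general position. This group is Abelian by Zariski's theorem.

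Let $c_x$ be the image of a meridian of $x^\vee$. The $c_x$ generate the image and have product $1$. The rank bounds follow from Lemma \ref{local}, applied to the line through $x$ and $x'$.
\end{proof}

\begin{rmk}\label{obstacle}
If $\tau$ has order $3$ or $4$, then $\im(\tau-1)$ need not split off over $\Z$, and the isometries $g_i$ need not preserve $H$. This is the only point where $(\ast)$ is used.
\end{rmk}

\section{The monodromy group}\label{s4}

We first bound $D_e$. We then produce monodromy operators by playing two isotropic vectors against each other.

\begin{thm}\label{defect}
If $e$ satisfies $(\ast)$, then $D_e$ is a finite group generated by two elements. Either $D_e\simeq(\Z/2)^2$, or every element of $\Mon(X)_e$ acts on $D_e$ as $\pm1$.
\end{thm}

\begin{proof}
If $R=0$, then $\Gamma=0$. Otherwise Propositions \ref{line} and \ref{abelian} provide the hypotheses of Lemma \ref{group}. In both cases $\Gamma$ has two generators, and either $2\Gamma=0$ or all isometries of $H$ preserving $R$ act on $\Gamma$ as $\pm1$. By Theorem \ref{glue}, these properties pass to $D_e$.
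\end{proof}

\subsection{Transvections attached to isotropic planes}
Let $U$ and $U'$ denote hyperbolic planes.

\begin{prop}\label{plane}
Let $e,e'$ be a basis of a primitive isotropic sublattice of $\Lambda$, and suppose that both satisfy $(\ast)$. Assume that $b\geq8$, or that $\Lambda=U\oplus U'\oplus K_0$ is even with $e\in U$ and $e'\in U'$. Then $t(e,e')\in\Mon(X)$.
\end{prop}

\begin{proof}
Suppose not. Then the class $\bar e'$ of $e'$ in $D_e$ is nonzero. Since $t(e',e)=t(e,e')^{-1}$, the situation is symmetric in $e$ and $e'$. Set
\[\widetilde K=\langle e,e'\rangle^\perp,\quad K=\widetilde K/\langle e,e'\rangle,\quad K_1=\{a\in\widetilde K: t(e',a)\in\Mon(X)\}.\]
The lattice $K$ has rank $b-4$. The group $\widetilde K/K_1$ embeds in $D_{e'}$, so it has two generators.

For $a\in K_1$, the operator $t(e',a)$ fixes $e$ and $e'$. So $K_1$ acts on $D_e$ and fixes $\bar e'\neq0$. By Theorem \ref{defect}, the kernel $K_2$ of this action has index at most two in $K_1$. For $x\in\Lambda_e^\vee$ with $(x,e')=0$ we have
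\begin{equation}\label{move}
t(e',a)x-x=-(a,x)e'.
\end{equation}
Let $p$ be a prime dividing the order of $\bar e'$. By \eqref{move}, $p$ divides $(a,x)$ for all $a\in K_2$ and all such $x$. These $x$ induce all the integral functionals on $K$. Therefore $\widetilde K/K_2$ surjects onto $K/pK$. As $\widetilde K/K_2$ has three generators, we get $b=7$, $K_2\neq K_1$ and $p=2$. This settles the case $b\geq8$.

In the remaining case, $\widetilde K/(K_1+\Z e)$ surjects onto $(\Z/2)^2$. Exchanging $e$ and $e'$, we see that the image of $K_0$ in $D_e/\langle\bar e'\rangle$ has order at least $4$. Let $J$ be the image of $K_0^\vee$ in the same group. Either $2D_e=0$, or an element of $K_1\setminus K_2$ acts on $D_e$ as $-1$. In both cases $2J=0$, in the second by \eqref{move}. So $|J|\leq4$, and $J$ is the image of $K_0$. This means that
\[K_0^\vee\subseteq K_0+\Z e'+T_e\subseteq\Lambda_e,\]
where the last inclusion holds because $e$ has divisibility one. Then $K_0$ is an even unimodular lattice of rank $3$, which is impossible.
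\end{proof}

\subsection{The main results}

\begin{cor}\label{anylattice}
Assume that $b\geq8$ and that all primitive isotropic vectors satisfy $(\ast)$. Then $\Mon(X)$ contains $t(e,e')$ for all orthogonal isotropic $e,e'\in\Lambda$. These isometries generate a normal subgroup of finite index of $\Or(\Lambda)$.
\end{cor}

\begin{proof}
The isometry $t(e,e')$ depends only on $e\wedge e'$. So it is a power of the isometry attached to a basis of a primitive isotropic plane, and Proposition \ref{plane} applies. Such planes exist, by two applications of Meyer's theorem. The subgroup generated is thus infinite and normal. It has finite index by Margulis' normal subgroup theorem.
\end{proof}

\begin{thm}\label{main}
Assume that $b\geq7$, that $\Lambda$ is even and contains a hyperbolic plane, and that the isotropic vectors of divisibility one satisfy $(\ast)$. Then:
\begin{enumerate}
\item $A_\Lambda$ is generated by two elements, and $\Lambda$ contains $U\oplus U'$;
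\item $\SOt(\Lambda)\subseteq\Mon(X)$;
\item $\Mon(X)\subseteq\W(\Lambda)$, unless $A_\Lambda\simeq(\Z/2)^2$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $e$ be any isotropic vector of divisibility one. Then $\Lambda\simeq U\oplus\Lambda_e$ with $e\in U$, and $T_e\subseteq\Lambda_e$. So $A_\Lambda=\Lambda_e^\vee/\Lambda_e$ is a quotient of $D_e$ and has two generators. As $\Lambda_e$ is indefinite of rank at least $5$, Theorem \ref{classical}(1) gives $\Lambda_e=U'\oplus K_0$. This proves (1).

Let $e',e''$ be a standard basis of $U'$. The lattice $\Lambda_e$ is generated by $e'$ and the vectors $e''+a-\frac12(a,a)e'$ with $a\in K_0$. Each of them is isotropic and lies in a hyperbolic plane of $\Lambda_e$. By Proposition \ref{plane} they all belong to $T_e$. Hence
\[T_e=\Lambda_e,\qquad D_e=A_\Lambda.\]
By (1), the form of $\Lambda$ has rank at least $5$ modulo every prime. Modulo $2$ it is alternating, so it has rank at least $6$. Theorem \ref{classical}(2) now gives (2).

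Finally, let $g\in\Mon(X)$. By Theorem \ref{classical}(3), there is $h\in\SOt(\Lambda)$ with $hg(e)=e$. By (2), $hg\in\Mon(X)_e$. It acts on $A_\Lambda=D_e$ as $g$ does, so (3) follows from Theorem \ref{defect}.
\end{proof}

\section{An application: normality and the Torelli Theorem}\label{s5}

In this Section $X$ satisfies the hypotheses of Theorem \ref{main}. We begin with \cite[Question 10.5]{Mar11}.

\begin{cor}\label{normal}
If the discriminant form of $\Lambda$ is not that of $D_4$, then $\Mon(X)$ is normal in $\Or(\Lambda)$.
\end{cor}

\begin{proof}
Orientation, determinant and the action on $A_\Lambda$ embed $\Or(\Lambda)/\SOt(\Lambda)$ in $\{\pm1\}^2\times\Or(A_\Lambda)$. If $A_\Lambda\not\simeq(\Z/2)^2$, the image of $\Mon(X)$ is central. If $A_\Lambda\simeq(\Z/2)^2$, then $\Or(A_\Lambda)$ is Abelian unless the quadratic form takes the same value on the three nonzero elements. That happens only for the form of $D_4$.
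\end{proof}

We can also measure the failure of the classical Torelli statement, up to a factor of at most four.

\begin{cor}
Assume that $A_\Lambda\not\simeq(\Z/2)^2$. Then
\[[\Or^+(\Lambda):\Mon(X)]=\epsilon\cdot|\Or(A_\Lambda)/\{\pm1\}|,\qquad\epsilon\in\{1,2,4\}.\]
Let $\psi\colon H^2(X',\Z)\to\Lambda$ be any parallel transport operator. If some Hodge isometry $\phi\colon\Lambda\to H^2(X',\Z)$ satisfies $\psi\phi\in\SOt(\Lambda)$, then $X$ and $X'$ are bimeromorphic. Conversely, if they are bimeromorphic, some Hodge isometry $\phi$ satisfies $\psi\phi\in\W(\Lambda)$.
\end{cor}

\begin{proof}
The map $\Or(\Lambda)\to\Or(A_\Lambda)$ is surjective by Theorem \ref{classical}(1). It stays surjective on $\Or^+(\Lambda)$, because $-\mathrm{id}_U\oplus\mathrm{id}_{U^\perp}$ reverses the orientation. The index formula follows from Theorem \ref{main}. For the rest, recall that $X$ and $X'$ are bimeromorphic exactly when some Hodge isometry is a parallel transport operator \cite[Theorem 1.3]{Mar11}.
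\end{proof}

\appendix
\section{Some results on lattices and reflection groups}\label{app}

We first state the classical results used above, and then prove two lemmas on glue groups.

\begin{thm}\label{classical}
Let $L$ be an even indefinite lattice.
\begin{enumerate}
\item If $A_L$ is generated by $\rk L-3$ elements, then $L$ splits off a hyperbolic plane and $\Or(L)\to\Or(A_L)$ is surjective \cite[Corollary 1.13.5, Theorem 1.14.2]{Nik79}.
\item Suppose that $L\supseteq U\oplus U'$, and that the form has rank at least $6$ modulo $2$ and at least $5$ modulo $3$. Then $\SOt(L)$ is generated by the $t(e,a)$, with $e$ isotropic of divisibility one and $a\in e^\perp$ \cite[Proposition 3.4]{GHS09}.
\item If $L\supseteq U\oplus U'$, then $\SOt(L)$ is transitive on isotropic vectors of divisibility one \cite[Proposition 3.3]{GHS09}.
\end{enumerate}
\end{thm}

Let $H$ be a free $\Z$-module of finite rank with a nondegenerate rational symmetric form. Let $H_\Q=S\oplus R$ be an orthogonal decomposition with $R$ definite. As before, $\widehat G$ is the group of isometries of $H$ that are trivial on $S$, and $G_0$ is generated by its reflections. Put $\Gamma=H/((H\cap S)\oplus(H\cap R))$. Projecting to $S$ shows that $\widehat G$ acts trivially on $\Gamma$. Projecting to $R$ gives $\Gamma\simeq L/(H\cap R)$, where $L$ is the image of $H$ in $R$.

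\begin{lem}\label{rotation}
If $w\in\widehat G$ has order $3$, $4$ or $6$ and $\rk(w-1)=2$, then $w\in G_0$.
\end{lem}

\begin{proof}
The orthogonal projection of $H$ to the plane $\im(w-1)$ is a module of rank one over the principal ring $\Z[w]\subset\C$. Identify it with $\Z[w]$. Let $s$ be complex conjugation on this plane and the identity on its orthogonal complement. Then
\[(s-1)H=\Z(w-\bar w)\subseteq(w-1)\Z[w]=(w-1)H\subseteq H.\]
So $s$ and $sw$ are reflections in $\widehat G$.
\end{proof}

\begin{lem}\label{group}
Let $G\subseteq\widehat G$ act irreducibly and nontrivially on $R$. Suppose that its image in $\widehat G/G_0$ is Abelian, generated by $c_1,\dots,c_r$ with product $1$. Suppose that for $i\neq i'$ there are representatives $w,w'\in G$ of $c_i,c_{i'}$ such that $(w-1)(w'-1)$ has rank at most $2$, and at most $1$ if $3\nmid|G|$.

Then $\Gamma$ is generated by two elements. Either $2\Gamma=0$, or every isometry of $H$ preserving $R$ acts on $\Gamma$ as $\pm1$.
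\end{lem}

\begin{proof}
Suppose first that $G_0=1$. Then $G$ is Abelian and irreducible, so it is generated by a root of unity $\xi$ acting on $R\simeq\Q(\xi)$. At least two of the $c_i$ are nontrivial, and they have no fixed vectors in $R$. Hence $\dim R\leq2$. The quotient $\Gamma$ of $L/(\xi-1)L$ has order at most $3$, and we are done.

Suppose now that $G_0\neq1$. For each reflection $s\in G_0$, take the two generators of $(s-1)L$. These vectors form a reduced crystallographic root system, which spans $R$ by irreducibility. It is preserved by every isometry of $H$ that preserves $R$. Its root and weight lattices satisfy
\[\mathcal Q\subseteq H\cap R\subseteq L\subseteq\mathcal P.\]
So $\Gamma$ is a subquotient of $\mathcal P/\mathcal Q$ on which $G$ acts trivially.

The group $G$ permutes the irreducible components transitively. As $G_0$ preserves each component, it does so through an Abelian group $\Pi$, which is then simply transitive. Let $k=|\Pi|$ and let $\nu$ be the rank of a component. Then $\mathcal P/\mathcal Q\simeq Z^k$, where $Z$ is cyclic or $(\Z/2)^2$. When $Z$ is cyclic, the automorphisms of a component act on it as $\pm1$. We will use the following observation. If $Z$ is killed by a prime $p$, then for every $w\in G$
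\begin{equation}\label{fix}
\dim_{\mathbb F_p}\Gamma\leq\dim_{\mathbb F_p}(Z^k)^w.
\end{equation}
Indeed, $\Gamma$ is a quotient of the $w$-coinvariants of a submodule of $Z^k$, and coinvariants and invariants have the same dimension.

\emph{Case $k=1$.} The statement is immediate.

\emph{Case $k=2$.} Choose $w\in G$ exchanging the components. If $Z=(\Z/2)^2$, we conclude by \eqref{fix}. If $Z$ is cyclic, then $\Gamma$ has two generators. An isometry $g$ acts on $Z^2$ by a signed permutation matrix, and $w$ acts by an antidiagonal one. In the dihedral group of these matrices, either $g\in\langle-1,w\rangle$ or $gwg^{-1}=-w$. In the first case $g$ acts on $\Gamma$ as $\pm1$. In the second $-1$ acts trivially on $\Gamma$, so $2\Gamma=0$.

\emph{Case $k\geq3$.} Choose two indices whose images $\alpha,\beta\in\Pi$ are nontrivial and are not one and the same involution. If $\Pi$ is not an elementary Abelian $2$-group, we take $\alpha$ of order $o(\alpha)\geq3$. Let $w,w'$ be the given representatives and $\delta=\rk((w-1)(w'-1))$. Then
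\begin{equation}\label{ranks}
\delta\geq\nu\,[\Pi:\langle\alpha,\beta\rangle],\qquad
\delta\geq\nu k\Big(1-\frac1{o(\alpha)}-\frac1{o(\beta)}\Big).
\end{equation}
For the first inequality, some element occurs exactly once in the list $1,\alpha,\beta,\alpha\beta$. So $ww'-w-w'+1$ is injective on each component, and each orbit of $\langle\alpha,\beta\rangle$ contributes at least $\nu$ to the rank. For the second, $\dim R^w\leq\nu k/o(\alpha)$ and $\dim R^{w'}\leq\nu k/o(\beta)$.

As $\delta\leq2$, we get $\nu\leq2$. Hence $|Z|\leq3$, with equality only if $\nu=2$. It remains to show that $\dim\Gamma\leq2$ when $|Z|=2$, and $\dim\Gamma\leq1$ when $|Z|=3$. By \eqref{fix}, $\dim\Gamma\leq k/\exp(\Pi)$.

If $o(\alpha)\geq3$, the second inequality of \eqref{ranks} gives $\nu k\leq12$ and excludes $\Pi=(\Z/3)^2$. Thus $k/\exp(\Pi)\leq2$. If $\nu=2$, then $k\leq6$ and $\Pi$ is cyclic. This gives both bounds.

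If $\Pi$ is an elementary Abelian $2$-group, the first inequality gives $\nu k\leq4\delta$. For $k=8$ we would have $\nu=1$ and $\delta=2$. But then $G$ would be a $2$-group of signed permutations, forcing $\delta\leq1$. So $k=4$ and $\dim\Gamma\leq2$. If $|Z|=3$, then $G$ acts on $Z^4$ through a $2$-group, hence semisimply, and it permutes the four factors transitively. The invariants have dimension at most one, and so does $\Gamma$.
\end{proof}

\end{document}
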